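# A cosmic no-hair theorem for general scalar potentials, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove future geodesic completeness and isotropisation for the Einstein equations coupled to scalar fields with a general inflationary potential, in every dimension $n+1\ge4$. The data need only vary slowly on a ball of a fixed number of Hubble radii. Their shear and kinetic energy may be large. As consequences, we obtain the nonlinear future stability of intermediate inflation and quintessence, and a proof of the topological inflation predicted by Linde and Vilenkin.

## 1. Introduction

Let $n\ge3$, let $(P,G)$ be a Riemannian manifold, and let $V\in C^\infty(P)$. We study a Lorentzian metric $g$ in dimension $n+1$ and a map $\phi$ into $P$ satisfying

$$\mathrm{Ric}_g=\phi^*G+\tfrac{2}{n-1}V(\phi)\,g,\qquad \mathrm{tr}_g\nabla d\phi=\operatorname{grad}V(\phi).\tag{1}$$

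The cosmic no-hair principle predicts that accelerated expansion erases anisotropy and inhomogeneity, whichever potential drives it.

### Previous results

For spatially homogeneous solutions, this was proved by Wald [W] for constant $V$ and by Kitada and Maeda [KM] for exponential $V$. Rendall [Re] proved it for decreasing potentials with $V\to0$ and $V'/V\to0$. For flat FLRW solutions with $n=3$, he also proved acceleration whenever $\limsup(-V'/V)<\sqrt2$. In [Re, §7] he posed the problem of treating inhomogeneous solutions. He left isotropisation for asymptotically exponential potentials open even in the homogeneous case.

Without symmetry, the known theorems concern special potentials.

- Friedrich [F1] treated constant $V>0$. See Fournodavlos [Fo] for a massless field and Mondal [M] for a class of large vacuum data.
- Ringström [R1] treated a nondegenerate positive minimum of $V$. Alho, Mena and Valiente Kroon [AMV] obtained decay, exponential in proper time, for perturbations of FLRW solutions under asymptotic conditions on $V$.
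- Ringström [R2], extending Heinzle and Rendall [HR], treated exactly exponential potentials with accelerated expansion. Bernhardt [B] treated a range of decelerating exponential potentials on $\mathbb T^3$.

To my knowledge, stability was unknown even for $V=\phi^{-\alpha}$.

Linde [L] and Vilenkin [V] predicted that the core of a topological defect can inflate forever at a *maximum* of $V$. The evidence I know of is heuristic or numerical [SSTM].

### Results

Initial data $(\Sigma,\bar g,\bar k,\phi_0,\phi_1)$ are smooth and satisfy the constraints. Here $\bar k$ is the Weingarten map, positive for expansion. "Development" means the maximal globally hyperbolic development. Where $V>0$, we measure everything in local Hubble units:

$$b=\sqrt{n(n-1)},\quad e^{2\omega}=\frac{2V}{b^2},\quad h=e^{2\omega(\phi)}\bar g,\quad K=e^{-\omega(\phi)}\bar k,\quad p=e^{-\omega(\phi)}\phi_1 .$$

Let $D$ and $\mathrm{Rm}$ be the connection and curvature of $h$. Let $\mathring K$ be the trace-free part of $K$, and put

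$$\mathcal I=(D\phi,\,Dp,\,DK,\,\mathrm{Rm}).$$

Call the data **$(R,N,\delta)$-homogeneous at a point** if some chart centred there contains the closed Euclidean ball $B_R$, and on this ball

$$V(\phi_0)>0,\qquad \mathrm{tr}K>0,\qquad \tfrac12 g_{\rm Eucl}<h<2g_{\rm Eucl},\qquad |D^j\mathcal I|_h<\delta\quad(0\le j\le N).$$

We use the following regularity assumption.

**(S)** $P$ is complete, $V>0$, and each of the tensors $\nabla^jR^P$ ($j\ge0$) and $\nabla^j\log V$ ($j\ge1$) is bounded.

Using the operator norm for the Hessian, set

$$\epsilon=\tfrac{n-1}{4}\sup|\nabla\log V|^2,\quad \beta=\sup\|\nabla^2\log V\|,\quad \kappa=\sup|\sec_P|,\quad \beta_n=\tfrac{2(n+1)}{n(n-1)}.$$

**Theorem 1 (no hair).** *Assume (S), $\epsilon<1$, and one of the following:*

- **(A)** $\beta+\frac2n\kappa\epsilon<\beta_n(1-\epsilon)^2$;
- **(B)** $P=\mathbb R$, $V'\le0$, *and* $|V''|\le \mathrm{const}\cdot|V'|$.

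*For every $Z>0$ there are positive constants $R,N,\delta_0,\nu,C$ with the following property. Suppose the data are $(R,N,\delta)$-homogeneous at a point, with $\delta\le\delta_0$ and $|p|+|\mathring K|\le Z$ on $B_R$. Then:*

1. *The development contains a region $\mathcal D=\{\tau\ge0,\ |x|<r(\tau)\}$, which includes the causal future of $B_1$, on which*
$$g=e^{-2\omega(\phi)}(-d\tau^2+h_\tau).\tag{2}$$
2. *On $\mathcal D$ we have $h_\tau\ge C^{-1}e^{4\nu(\tau-\tau')}h_{\tau'}$ for $\tau\ge\tau'$, and*
$$|K|+|p|\le C,\qquad|\mathring K|\le Ce^{-\nu\tau},\qquad |D^j\mathcal I|\le C\delta e^{-(j+1)\nu\tau}\quad(2j+3\le N).$$
3. *Every causal geodesic starting in $B_1$ is future complete.*

*If the hypothesis holds at every point of $\Sigma$, then (2) and these estimates hold on $J^+(\Sigma)=[0,\infty)\times\Sigma$. The development is then future causally geodesically complete.*

The bound $\epsilon<1$ is sharp. For an exponential potential with $1\le\epsilon<n$, the flat FLRW solution with scale factor $t^{1/\epsilon}$ violates the first estimate in conclusion 2.

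**Theorem 2 (stability).** *Take data on a closed manifold with $\mathrm{tr}\bar k>0$. Suppose their lift to the universal cover is left-invariant on a Lie group whose left-invariant metrics all have nonpositive scalar curvature. Assume that $(P,G,V)$ is as in Theorem 1, or that:*

**(Q)** *There is one scalar field, with $V>0$ and $V'<0$ on $(\phi_{\min},\infty)$. Either $\phi_{\min}=-\infty$, or $V\to\infty$ at $\phi_{\min}$. As $\phi\to\infty$, each derivative of $V'/V$ is bounded, $\limsup(-V'/V)<2/\sqrt{n-1}$, and either $V''/V'$ is bounded or $V'/V$ converges.*

*Then all data in a $C^\infty$-neighbourhood have future causally geodesically complete developments. The conclusions of Theorem 1 hold to the future of some Cauchy surface.*

*In case (Q), $\phi\to\infty$ along each $\tau$-line. If also $-V'/V\to\lambda$, the ratio of kinetic to potential energy tends to $\epsilon_\infty/(n-\epsilon_\infty)$, where $\epsilon_\infty=(n-1)\lambda^2/4$.*

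For $n=3$, the condition on the group admits Bianchi types I–VIII, and so flat and open FLRW models. Condition (Q) admits the tails $\phi^{-\alpha}$ ($\alpha>0$), $e^{-\phi^\alpha}$ ($0<\alpha<1$) and $e^{1/\phi}-1$. It also admits $\phi^\alpha e^{-\lambda\phi}$ for $0<\lambda<2/\sqrt{n-1}$.

Theorem 2 thus answers both of Rendall's questions for the system (1) and the class (Q). Unlike [Re], we assume bounds on higher derivatives of $V$ and include no other matter. We do not claim optimal decay rates.

**Theorem 3 (topological inflation).** *Let $P=\mathbb R^d$ with $1\le d\le n$. Let $V$ be any smooth function with $V(0)>0$ and $dV(0)=0$, such that the eigenvalues of $\nabla^2\log V(0)$ lie in $(-\beta_n,0)$. There are $R,N$, and for each sufficiently small $a>0$ there is $\delta>0$, with the following property.*

*Let $\Omega\subset\Sigma$ be an embedded closed $d$-disc, and suppose the data are $(R,N,\delta)$-homogeneous at each of its points. Suppose also that:*

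- *$|\phi_0|<2a$ and $|p|+|\mathring K|<a/2$ on $\Omega$;*
- *$|\phi_0|>a$ on $\partial\Omega$, and $\phi_0|_{\partial\Omega}$ is not null-homotopic in $\mathbb R^d\setminus\{0\}$.*

*Then the development contains a future timelike curve $\sigma$ of infinite length starting in $\Omega$. On $I^-(\sigma)\cap J^+(\Sigma)$, formula (2) and the estimates of Theorem 1 hold, and $(\phi,p,K)\to(0,0,I)$ uniformly as $\tau\to\infty$.*

The observer $\sigma$ therefore sees convergence to the de Sitter space at the top of the potential. The hypotheses are open, and §7 gives examples.

For $n=3$ and $V\propto(|\phi|^2-v^2)^2$, the condition on $V$ is $v>\sqrt3$, that is, $v>\sqrt{3/8\pi}\,m_{\rm Pl}\approx0.345\,m_{\rm Pl}$. The numerical threshold found in [SSTM] is about $0.33\,m_{\rm Pl}$.

### Method

Branding and Kröncke [BK] conformally rescale a fixed expanding spacetime so that the speed of light is integrable in time. They then close covariant energy estimates for sections of bundles twisted by $\phi^*TP$. We apply this idea to the unknown metric, with the solution-dependent conformal factor $V(\phi)$. Only derivatives of $\log V$ then appear, so no background solution is needed.

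We also use Friedrich's reduction through the Bianchi identities [F2], and localisation as in [R1]. The combination of crude high-order energy estimates with low-order ODE estimates comes from work on big bang singularities [FRS, OPR]. The guiding heuristic is the long-wavelength approximation [SB].

We take from the standard Cauchy theory [CB, R3] local existence, geometric uniqueness and Cauchy stability. We also use the fact that a globally hyperbolic solution with data on an open subset of $\Sigma$ embeds in the development of $\Sigma$.

## 2. An ODE criterion

In §§2–5 we assume (S). Replace $G$ by $G/b^2$, and put $w=\operatorname{grad}\omega$ and $\hat g=e^{2\omega(\phi)}g$. Then $|w|^2\le n\epsilon$, and (1) becomes

$$\mathrm{Ric}_g=b^2\phi^*G+n\hat g,\qquad \mathrm{tr}_{\hat g}\nabla d\phi=w,\tag{3}$$

where $\nabla$ is still the connection of $g$. The gauge (2) is the Gaussian gauge of $\hat g$, and in it $p=\partial_\tau\phi$. Write

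$$K=HI+bs,\quad \mathrm{tr}\,s=0,\quad z=(p,s),\quad \Gamma=\sqrt{1+|z|^2},\quad \chi=\Gamma+\langle w,p\rangle .$$

An **$\eta$-orbit** is a $C^1$ curve $(\phi,p,s)$ on an interval $[0,T]$, with $p\in T_\phi P$ and $s$ a trace-free symmetric matrix, such that

$$\dot\phi=p,\qquad \nabla_\tau z=-(n\Gamma+\langle w,p\rangle)z-(w,0)+\mathrm{err},\qquad|\mathrm{err}|\le\eta.\tag{4}$$

For $\eta=0$ these are the Bianchi I equations. Along an $\eta$-orbit, consider their linearisation in $(\phi,p)$:

$$\begin{aligned}\nabla_\tau\xi&=\pi,\\ \nabla_\tau\pi&=-(n\Gamma+\langle w,p\rangle)\pi-\langle np/\Gamma+w,\pi\rangle p-\nabla_\xi w-\langle\nabla_\xi w,p\rangle p+R^P(p,\xi)p.\end{aligned}\tag{5}$$

Call a set $\mathcal K$ of initial values **inflationary** if there are $\eta,M>0$ and $\gamma\in(0,1]$ such that every $\eta$-orbit starting in $\mathcal K$ has the following properties.

- **(I1)** $|z|\le M$.
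- **(I2)** $\chi\ge\gamma$ for $\tau\ge M$.
- **(I3)** For $\tau\ge\tau'$, every solution of (5) satisfies
$$|(\xi,\pi)(\tau)|\le M\exp\Big(\int_{\tau'}^\tau(\chi-\gamma)\Big)\,|(\xi,\pi)(\tau')|.$$

Thus neighbouring orbits may separate exponentially, provided space expands faster.

**Theorem 4.** *Assume (S), and let $\mathcal K$ be inflationary. Then the conclusions of Theorem 1 hold when the bound by $Z$ is replaced by the condition that $(\phi,p,s)\in\mathcal K$ at each point of $B_R$, in some orthonormal frame.*

Theorem 4 needs neither $\epsilon<1$ nor (A) or (B). We prove it in §§3–4 and verify its hypothesis in §5.

## 3. Structure of the equations

Consider a solution in the gauge (2) with $H>0$. Spatial tensors may take values in tensor powers of $\phi^*TP$. Let $\nabla_\tau$ be the $\hat g$-covariant derivative along $\partial_\tau$. Both $\nabla_\tau$ and $D$ include the pull-back connection, and both are metric. The Weingarten map of the slices in $\hat g$ is

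$$\Theta=\tfrac12h^{-1}\partial_\tau h=K+\langle w,p\rangle I .$$

We write $*$ for linear combinations of contractions. As in [BK, §3], the commutators are

$$\begin{aligned}[D_i,D_j]T&=(\mathrm{Rm}+R^P*D\phi*D\phi)*T,\\ [\nabla_\tau,D_i]T&=-\Theta_i^jD_jT+(D\Theta+R^P*p*D\phi)*T.\end{aligned}\tag{6}$$

The $D\Theta$ term is absent if $T$ has no spatial indices.

By *target tensors* we mean $\nabla^jw$ and $\nabla^jR^P$, $j\ge0$, evaluated at $\phi$. They are bounded. Let $\mathcal G$ denote any sum of contractions of $\mathrm{Rm}$, $D^2\phi$ or $D\phi\otimes D\phi$ with products of target tensors.

The lapse is $\mathcal N=e^{-\omega}$, and the ADM evolution equation is

$$\partial_\tau\bar k=\bar\nabla^2\mathcal N-\mathcal N\big(\mathrm{Ric}_{\bar g}+(\mathrm{tr}\bar k)\bar k-\mathrm{Ric}_g|_{T\Sigma}\big).$$

Substitute $\bar g=\mathcal N^2h$ and $\bar k=K/\mathcal N$ here, in the Hamiltonian constraint, and in the wave equation. This gives

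$$\begin{aligned}H^2&=\Gamma^2+\mathcal G,\\ \nabla_\tau K&=-(nH+\langle w,p\rangle)K+nI+\mathcal G,\\ \nabla_\tau p&=-(nH+\langle w,p\rangle)p-w+\mathcal G.\end{aligned}\tag{7}$$

These equations lose derivatives, so we also need a hyperbolic system.

### The hyperbolic system

Let $\Psi=\nabla d\phi$, and let $\mathbf R$ be the $(1,3)$ curvature tensor of $g$. Let $U$ consist of $\Theta$ and all the spatial tensors obtained by splitting $d\phi$, $\Psi$ and $\mathbf R$ along $\partial_\tau$.

A **coefficient**, always denoted $c$, is a polynomial in $U$, the target tensors, $\Gamma^{\pm1}$ and $(H+\Gamma)^{-1}$, formed by tensor products and contractions.

**Lemma 5.**

*(a) $U$ is a polynomial in $K,p,D\phi$ and the target tensors, plus terms linear in $D^2\phi,Dp,D\Theta,\mathrm{Rm}$ with such polynomials as factors.*

*(b) $\nabla_\tau U=A^iD_iU+c$. Here $A$ is parallel, and for every covector $\zeta$ the map $A(\zeta)$ is symmetric with norm at most $|\zeta|$.*

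*Proof.* The connections of $g$ and $\hat g$ differ by $w*d\phi$. Their curvatures differ by $w*\Psi+(\nabla w+w*w)*d\phi*d\phi$.

(a) We have
$$(\hat\nabla d\phi)_{ij}=D_iD_j\phi-\Theta_{ij}p,\qquad(\hat\nabla d\phi)_{i0}=D_ip-\Theta_i^jD_j\phi .$$
These determine $\Psi_{ij}$ and $\Psi_{i0}$, and the wave equation in (3) determines $\Psi_{00}$. The Gauss and Codazzi equations for $\hat g$ give the components of $\mathbf R$ with at most one time index. The equation for $\mathrm{Ric}_{ij}$ in (3) gives the remaining components.

(b) Regard $\Psi$ as a bundle-valued 1-form and $\mathbf R$ as an endomorphism-valued 2-form. We claim that their covariant exterior derivatives and their divergences, traced with $\hat g$, are coefficients.

For $\Psi$, this follows from the Ricci identity and the derivative of the wave equation. For $\mathbf R$, it follows from the second Bianchi identity and its contraction, because (3) gives $\nabla\mathrm{Ric}_g=\Psi*d\phi+w*d\phi*\hat g$. Both sides of the contracted identity contain one inverse metric, so no factor $e^{\omega}$ remains.

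Write either form as $d\tau\wedge F_0+F_1$. Replacing $\nabla$ by $(\nabla_\tau,D)$ produces only coefficients. Hence, in an orthonormal frame,

$$\nabla_\tau F_1=e^i\wedge D_iF_0+c,\qquad \nabla_\tau F_0=\iota_{e_i}D_iF_1+c .$$

Exterior and interior multiplication are adjoint, so this system has the stated form.

The components of $d\phi$ satisfy equations $\nabla_\tau(\cdot)=c$, by the definition of $\Psi$. So does $\Theta$, by the Riccati equation for $\hat g$. ∎

### Differentiated equations

Put

$$W=(D\phi,DU,\mathrm{Rm}),\quad Y=(D\phi,Dp,Ds,\mathrm{Rm}),\quad W_m=D^{m-1}W,\quad Y_m=D^{m-1}Y .$$

Let $\mathcal P_m$ denote any finite sum of terms $c*W_{m_1}*\dots*W_{m_q}$ with $m_i\ge1$ and $\sum m_i=m$. Write $\mathcal Q_m$ if every term has $q\ge2$.

The chain rule gives $Dc=c*W$. Hence $D\mathcal P_m\subset\mathcal P_{m+1}$ and $D\mathcal Q_m\subset\mathcal Q_{m+1}$. Both $Y$ and $\mathcal G$ are of type $\mathcal P_1$. By (7),

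$$H=\Gamma+\mathcal P_1,\qquad\Theta=\chi I+bs+\mathcal P_1,\qquad\text{and (4) holds with }\mathrm{err}=\mathcal P_1.\tag{8}$$

Let $\mathcal L$ be the following block-diagonal operator on $Y$:

- on $(D\phi,Dp)$, the operator on the right of (5), minus $\chi$;
- on $Ds$, multiplication by $-2\chi-(n-1)\Gamma$;
- on $\mathrm{Rm}$, multiplication by $-2\chi$.

**Lemma 6.** *For every $m\ge1$,*

$$\nabla_\tau W_m=A^iD_iW_m-\Theta\cdot W_m+c_1W_m+\mathcal Q_m,\tag{9}$$

$$W_m=c*Y_m+\mathcal Q_m+\mathcal P_{m+1},\tag{10}$$

$$\nabla_\tau Y_m=(\mathcal L-(m-1)\chi)Y_m+s*c*Y_m+\mathcal Q_m+\mathcal P_{m+1}.\tag{11}$$

*Here $\Theta\cdot$ is the sum of the actions of $\Theta$ on the $m-1$ derivative indices. The coefficient $c_1$ acts only on the indices of $W$ and does not depend on $m$.*

*Proof.* We begin with $m=1$.

For (9), Lemma 5(b) and (6) give $\nabla_\tau DU=A^iD_iDU+c*W$. Also $\nabla_\tau D\phi=Dp-\Theta D\phi$. The variation formula for curvature has the form

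$$\nabla_\tau\mathrm{Rm}_{ijkl}=\pm\big(D_i(D_k\Theta_{lj}-D_l\Theta_{kj})-D_j(D_k\Theta_{li}-D_l\Theta_{ki})\big)+\Theta*\mathrm{Rm}.\tag{12}$$

By the Codazzi equation, the inner brackets are coefficients. So the right side is $c*W$. This proves (9), with $A$ extended by zero on $D\phi$ and $\mathrm{Rm}$.

For (10), Lemma 5(a) and (8) give $U=U_0+\mathcal P_1$, where $U_0$ is a polynomial in $p,s,\Gamma$ and the target tensors. Thus $DU=c*Y+\mathcal P_2$.

For (11), differentiate (4) using (6), (8) and (10). Modulo $s*c*Y+\mathcal P_2$, we may replace $\Theta$ by $\chi I$ in undifferentiated factors and $D\Gamma$ by $\langle p,Dp\rangle/\Gamma$. We may also discard the commutator term $D\Theta*s$. What remains is the first two blocks of $\mathcal L$.

In (12), $D^2\Theta$ is of type $\mathcal P_2$. By scaling, the bilinear term equals $-2\chi\mathrm{Rm}$ when $\Theta=\chi I$. This gives the last block.

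For general $m$, apply $D^{m-1}$. A derivative falling on a coefficient creates one extra factor of $W$. So does each commutator term in (6), except $-\Theta_i^jD_jT$, and the total weight is as stated. The excepted terms sum to $-\Theta\cdot W_m$ and $-\Theta\cdot Y_m$ respectively. In the latter we substitute (8). ∎

## 4. Proof of Theorem 4

Let $\nu=\gamma/2$. We will choose a number $\rho>0$, then an integer $\ell>n$, and finally $\delta_0$. Put

$$r(\tau)=1+\rho(1+e^{-\gamma\tau}),\qquad R=r(0),\qquad N=2\ell+1 .$$

Constants $C$ are independent of $\ell$, while constants $C_\ell$ may depend on it. Neither depends on $\delta$ or on the time $T$ below.

By Lemma 5(a), initially $|W_m|\le C_\ell\delta$ for $m\le2\ell$. Suppose a smooth solution in the gauge (2) exists on $\mathcal D_T=\{0\le\tau\le T,\ |x|\le r(\tau)\}$ and satisfies

$$|W_m|\le\sqrt\delta\,e^{-m\nu\tau}\qquad(1\le m\le\ell).\tag{13}$$

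We will improve $\sqrt\delta$ to $C_\ell\delta$.

**Step 1: the geometry.** By (7) and (13), $|H^2-\Gamma^2|\le C|W|$, with $C$ depending only on $n$ and the target tensors. So $H$ stays positive and $|H-\Gamma|\le C|W|/\Gamma$.

In a parallel frame, each $\tau$-line is therefore an $\eta$-orbit, with error at most $C\sqrt\delta e^{-\nu\tau}$. By (I1) and Lemma 5(a), $U$ is bounded. Hence every coefficient is bounded.

The damping rate of $s$ in (4) is $\chi+(n-1)\Gamma$, which is at least $2$ for $\tau\ge M$. Together with (8) and (I2), this gives

$$|s|\le Ce^{-\nu\tau},\qquad \gamma-Ce^{-\nu\tau}\le\Theta\le C.\tag{14}$$

Integration gives $h_\tau\ge C^{-1}e^{2\gamma(\tau-\tau')}h_{\tau'}$ and, for some $\alpha_0>0$,

$$\alpha_0^2e^{2\gamma\tau}g_{\rm Eucl}\le h_\tau\le Ce^{C\tau}g_{\rm Eucl}.\tag{15}$$

The constant $\alpha_0$ is independent of $\rho$ and $\ell$. Fix $\rho=2/(\alpha_0\gamma)$.

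The coordinate speed of light is at most $\alpha_0^{-1}e^{-\gamma\tau}=|\dot r|/2$. So the lateral boundary of $\mathcal D_T$ is spacelike, and past-directed causal curves cannot leave through it. Every causal curve travels a coordinate distance of at most $\rho/2$.

**Step 2: the energy.** Let

$$\mathcal E(\tau)=\sum_{m=1}^{2\ell}e^{2m\nu\tau}\int_{B_{r(\tau)}}|W_m|^2\,dv_{h_\tau}.$$

Differentiate using (9). The term containing $A$ is a divergence. Since $\|A(\zeta)\|\le|\zeta|$, its flux is dominated by the contribution of the shrinking boundary.

By (14), the weight and the term $\Theta\cdot W_m$ together contribute a growth rate of at most

$$2m\nu-2(m-1)\gamma+C_\ell e^{-\nu\tau}\le2\nu+C_\ell e^{-\nu\tau}.$$

The coefficient $c_1$ and the volume form contribute at most $C$.

In a term of $\mathcal Q_m$ with $m\le2\ell$, order the weights so that $m_1$ is largest. All the others are at most $\ell$. By (13), $e^{m\nu\tau}$ times this term is bounded by $C_\ell\sqrt\delta\,e^{m_1\nu\tau}|W_{m_1}|$. Therefore

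$$\dot{\mathcal E}\le(C+C_\ell e^{-\nu\tau}+C_\ell\sqrt\delta)\,\mathcal E .$$

If $C_\ell\sqrt\delta\le1$, then $\mathcal E\le C_\ell\delta^2e^{(C+1)\tau}$. The exponent does not depend on $\ell$.

**Step 3: pointwise bounds at high order.** For any spatial tensor $F$, Kato's inequality and (15) give $|\partial|F||\le Ce^{C\tau}|DF|$.

Apply the Euclidean embeddings $W^{1,q_i}\subset L^{q_{i+1}}$, where $1/q_i=(n-i)/(2n)$, to the norms of $F$ and its covariant derivatives. The radii $r(\tau)$ lie in $[1,R]$, so

$$\sup|F|\le Ce^{C\tau}\sum_{i=0}^n\|D^iF\|_{L^2(h_\tau)}.$$

The constant is independent of the type of $F$. Hence, for some $\Lambda$ independent of $\ell$,

$$|W_m|\le C_\ell\delta\,e^{(\Lambda-m\nu)\tau}\qquad(m\le m_*:=2\ell-n).$$

Fix $\ell>n$ with $(\ell-n)\nu\ge\Lambda$. Then

$$|W_{m_*}|\le C_\ell\delta\,e^{-\ell\nu\tau}.\tag{16}$$

**Step 4: descent.** Put $\nu_m=\nu\min(m,\ell)$ and

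$$X=\max_{m\le m_*}\sup_{\mathcal D_T}e^{\nu_m\tau}|W_m| .$$

The sequence $\nu_m$ is nondecreasing and subadditive. Bound the factor of highest weight using $X$, and the other factors using (13). This gives

$$|\mathcal Q_m|\le C_\ell\sqrt\delta\,Xe^{-\nu_m\tau}\qquad(m\le m_*).$$

We prove by downward induction on $m$ that

$$|W_m|\le C_\ell(\delta+\sqrt\delta X)e^{-\nu_m\tau}.\tag{17}$$

For $m=m_*$ this is (16). Suppose it holds for $m+1$. Then the terms $\mathcal Q_m+\mathcal P_{m+1}$ in (10) and (11) are bounded by the right side of (17).

By (I2) and (I3), the propagator of $\mathcal L-(m-1)\chi$ along a $\tau$-line is bounded by $C_\ell e^{-m\gamma(\tau-\tau')}$. The perturbation $s*c$ is integrable in time by (14), so it changes only the constant.

Since $m\gamma>\nu_m$, Duhamel's formula for (11) bounds $Y_m$ by the right side of (17). Equation (10) then bounds $W_m$, which completes the induction.

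Thus $X\le C_\ell(\delta+\sqrt\delta X)$. For small $\delta_0$ we obtain

$$|W_m|\le C_\ell\delta\,e^{-m\nu\tau}\qquad(m\le\ell),\tag{18}$$

which strictly improves (13).

**Step 5: continuation.** Suppose the solution exists and satisfies (13) for $\tau<T<\infty$.

If $W_m$ is bounded for $m\le\ell'$, where $\ell'>n$, the calculations of Steps 2 and 3 bound $W_m$ for $m\le2\ell'-n$. On a finite interval this needs no smallness. Since $2\ell'-n>\ell'$, all the $W_m$ are bounded.

Integrating $\partial_\tau h=2h\Theta$ and $\partial_\tau\phi=p$ bounds all spatial coordinate derivatives. The equations then bound the time derivatives. As $P$ is complete, the solution extends smoothly to $\tau=T$.

To go beyond $T$, or to start at $T=0$, extend the data on $B_{r(T)}$ smoothly to a larger ball and solve the wave-gauge reduced equations. The result solves (1) in the domain of dependence of $B_{r(T)}$.

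Pass to Gaussian coordinates for $\hat g$. For a short time, the region $\{\tau\ge T,\ |x|\le r(\tau)\}$ lies in that domain of dependence, because its lateral boundary is strictly spacelike. The two solutions join smoothly, since (7) determines all $\tau$-derivatives from the data.

By continuity, the solution exists and satisfies (18) for all $\tau\ge0$. By Step 1, $\mathcal D$ is globally hyperbolic and contains the causal future of $B_1$. It therefore embeds in the development. Since $D^j\mathcal I$ is of type $\mathcal P_{j+1}$, conclusions 1 and 2 follow.

**Step 6: completeness.** From (4) and (18),

$$\partial_\tau(\omega+\log\Gamma)=-n|z|^2/\Gamma+O(e^{-\nu\tau}).$$

Hence $\omega(\phi)$ is bounded above on $\mathcal D$.

Write the tangent of a causal geodesic with affine parameter $\lambda$ as $Ee_0+v$. Here $e_0=e^\omega\partial_\tau$, and $v$ is spatial with $|v|_g\le E$. Then $d\tau/d\lambda=e^\omega E$, and

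$$\frac{dE}{d\tau}=-\frac{g(Kv,v)}{E}+e^{-\omega}v(\omega\circ\phi)\le Ce^{-\nu\tau}E .$$

We used $H>0$, (14) and (18). So $E$ is bounded.

An inextendible geodesic from $B_1$ stays in $|x|\le1+\rho/2$, and therefore reaches every value of $\tau$. Since $d\tau/d\lambda$ is bounded, it is future complete.

Finally, suppose the hypothesis holds everywhere. The normal exponential map of $\hat g$ is then a local diffeomorphism from $[0,\infty)\times\Sigma$ to $J^+(\Sigma)$. It is onto by conclusion 1.

It is also injective. A normal geodesic from $\Sigma$ that ends in one of the regions $\mathcal D$ lies entirely in that region, so it is one of its $\tau$-lines. ∎

## 5. Proof of Theorem 1

We show that any set on which $|z|$ is bounded is inflationary. Below, "eventually" means after a time that is uniform over the $\eta$-orbits starting in that set.

The variable $u=z/\Gamma$ lies in the open unit ball, and $\Gamma=(1-|u|^2)^{-1/2}$. Equation (4) becomes

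$$\nabla_\tau u=-\Gamma^{-1}\big(nu+(w,0)+\mathrm{err}'\big),\qquad|\mathrm{err}'|\le\eta.\tag{19}$$

Increase $\epsilon$ slightly, keeping the strict inequalities in the hypotheses, and take $\eta$ small. By (19), $|u|$ stays uniformly below $1$, and eventually $|u|^2\le\epsilon/n$. From then on,

$$\Gamma^2\le(1-\epsilon/n)^{-1},\qquad|\langle w,p\rangle|\le\epsilon\Gamma,\qquad\chi\ge1-\epsilon .$$

This proves (I1) and (I2). Completing the square bounds the damping in (5):

$$(n\Gamma+\langle w,p\rangle)|\pi|^2+\tfrac n\Gamma\langle p,\pi\rangle^2+\langle w,\pi\rangle\langle p,\pi\rangle\ge\big(n-\tfrac54\epsilon\big)|\pi|^2.\tag{20}$$

The coefficients of (5) are bounded, so it suffices to prove (I3) eventually.

**Case (A).** Recall that $G$ was divided by $b^2$. The terms containing $\xi$ in the second equation of (5) are bounded by $B|\xi|$, where

$$B=\frac{b^2\,(\beta+\frac2n\kappa\epsilon)}{2(1-\epsilon/n)}<\frac{(n+1)(1-\epsilon)^2}{1-\epsilon/n}\le(1-\epsilon)\big(n+1-\tfrac94\epsilon\big).$$

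The last inequality holds because $\frac{n+1}n+\frac94\le n+1$ for $n\ge3$.

Put $y_1=e^{-\int\chi}|\xi|$ and $y_2=e^{-\int\chi}|\pi|$. By (20), almost everywhere

$$\dot y_1\le-(1-\epsilon)y_1+y_2,\qquad \dot y_2\le By_1-\big(n+1-\tfrac94\epsilon\big)y_2 .$$

Choose $\alpha$ with $B/(1-\epsilon)<\alpha<n+1-\frac94\epsilon$. Then $\alpha y_1+y_2$ decays at a uniform exponential rate, which is (I3).

**Case (B).** Here $w\le0$ and $|w'|\le C|w|$. Take $\eta=\iota^2$ with $\iota$ small. The constants below are independent of $\iota$, although the waiting times may depend on it. Set

$$f=-n\Gamma p-(1+p^2)w,\qquad\theta=-\partial_pf,\qquad y=(1+p^2)w'.$$

Then $\dot p=f+O(\iota^2)$, and (5) reads $\ddot\xi+\theta\dot\xi+y\xi=0$. By (20) and (4), eventually $\theta\ge1$, $p\ge-\iota$ and $|s|\le\iota$.

Along an exact isotropic orbit, $p$ itself solves the linearised equation. We use the positive substitute $q=p+2\iota\ge\max(\iota,|p|)$ and compare it with $v=|w|+\iota$. We have

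$$|\dot v|\le Cqv,\qquad \dot q=-n\Gamma q+F,\qquad v\le F\le Cv .$$

For a large constant $C_1$, it follows that $\pm\frac{d}{d\tau}\log(ve^{\pm C_1q})\le Cv$. Since $q$ is bounded,

$$\tfrac{d}{d\tau}(v^{-1}e^{-C_1q})\ge-C,\qquad\tfrac{d}{d\tau}(v^{-1}e^{C_1q})\le C .$$

Since $v$ is bounded too, we obtain, for either order of $\tau$ and $\tau'$,

$$v(\tau)/v(\tau')\le C(1+|\tau-\tau'|).\tag{21}$$

Duhamel's formula for $q$ now gives $v/C\le q\le Cv$ eventually. So $q$ also satisfies (21), the ratio $\alpha=f/q$ is bounded, and $|y|\le Cq$.

Differentiation gives

$$\dot q=f+O(\iota q),\qquad \dot f=-\theta f-yp+O(\iota^2)=-\theta f-yq+O(\iota q).$$

Hence $\alpha=\dot q/q+O(\iota)$ and $\dot\alpha+\alpha^2+\theta\alpha+y=O(\iota)$. In the variables $\xi$ and $\tilde\pi=\pi-\alpha\xi$, system (5) is therefore an $O(\iota)$ perturbation of

$$\dot\xi=(\dot q/q)\xi+\tilde\pi,\qquad\dot{\tilde\pi}=-(\theta+\dot q/q)\tilde\pi .$$

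By (21) for $q$, and because $\theta\ge1$, this triangular system has propagator bounded by $C(1+\tau-\tau')$. This is at most $Ce^{(1-\epsilon)(\tau-\tau')/4}$.

For small $\iota$, Gronwall's inequality bounds the propagator of (5) by $Ce^{(1-\epsilon)(\tau-\tau')/2}$. Since $\chi\ge1-\epsilon$, (I3) follows.

In both cases, Theorem 4 now gives Theorem 1. ∎

## 6. Proof of Theorem 2

**The homogeneous solution.** Solve the homogeneous equations on the group. By uniqueness, the solution descends to the closed manifold.

Put $\varkappa=-\mathrm{scal}_h/b^2\ge0$ and $\Gamma_0=\sqrt{1+|p|^2}$. The Hamiltonian constraint, the Raychaudhuri equation and the wave equation are

$$\begin{aligned}H^2&=\Gamma_0^2+|s|^2+\varkappa,\\ \dot H&=-\langle w,p\rangle H-n|p|^2-n|s|^2-\varkappa,\\ \nabla_\tau p&=-(nH+\langle w,p\rangle)p-w.\end{aligned}\tag{22}$$

So the physical Hubble rate $\mathsf H=e^\omega H$ is positive and nonincreasing. By the constraint, it bounds $\bar k$, $\phi_1$ and $V(\phi)$. The solution therefore exists for all future proper time $t$.

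**Under the hypotheses of Theorem 1.** Since $H\ge\Gamma_0$,

$$\tfrac{d}{d\tau}|p|\le-\Gamma_0^2\big(n|p|/\Gamma_0-\sqrt{n\epsilon}\big).$$

Thus $p$ is bounded, and $\omega$ is Lipschitz in $\tau$. Because $dt=e^{-\omega}d\tau$, it follows that $\tau\to\infty$ as $t\to\infty$. The same inequality then gives $\limsup n|p|^2/\Gamma_0^2\le\epsilon<1$.

Next, (22) gives

$$\frac{d}{d\tau}\log\frac H{\Gamma_0}\le-\Big(1-\frac{n|p|^2}{\Gamma_0^2}\Big)\frac{H^2-\Gamma_0^2}{H}.$$

Since $(H^2-\Gamma_0^2)/H\ge\log(H/\Gamma_0)\ge0$, we get $H/\Gamma_0\to1$, and so $s\to0$. Hence $\Theta=\chi I+o(1)$, with $\liminf\chi\ge1-\epsilon$.

Evolve a left-invariant $h$-orthonormal frame by $\dot e_i=-\Theta e_i$. The $e_i$ tend to zero in the Lie algebra. The array $\mathsf c$ of their structure constants satisfies $\dot{\mathsf c}=-\chi\mathsf c+o(1)\mathsf c$, so it also tends to zero.

Each $D^j\mathcal I$ is a polynomial in $\mathsf c$ and $K$ that vanishes when $\mathsf c=0$. Thus $D^j\mathcal I\to0$.

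For any fixed $R$, the left translates of $x\mapsto\exp(x^ie_i)$ eventually descend to charts containing $B_R$. In these charts $h\to g_{\rm Eucl}$, because $\mathsf c\to0$.

All sufficiently late slices therefore satisfy the hypotheses of Theorem 1 at every point, with strict inequalities and one value of $Z$. By Cauchy stability, so does a Cauchy surface in the development of any sufficiently close data. Theorem 1 applies.

**Under (Q).** We first show that $\phi\to\infty$ for the homogeneous solution. We have

$$\phi_{tt}+n\mathsf H\phi_t=-V'(\phi)>0 .$$

So $\phi_t\exp(n\int\mathsf H\,dt)$ increases, and $\phi$ is eventually monotone.

Suppose $\phi$ were bounded above. Then $\mathsf H$ would have a positive lower bound, and the negative part of $\phi_t$ would decay exponentially. So $\phi$ would converge, and its limit would lie in $(\phi_{\min},\infty)$ because $V(\phi)$ is bounded. The equation would then give $\liminf\phi_t>0$, a contradiction.

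Choose a large $\phi_*$ and modify $V$ on $\phi<\phi_*$, so that it is nonincreasing on $\mathbb R$ and satisfies the hypotheses of Theorem 1.

- If $V''/V'$ is bounded, continue $-V'/V$ as a positive function that is constant near $-\infty$ and has supremum below $2/\sqrt{n-1}$. This gives (B).
- If $-V'/V\to\lambda$, then $(V'/V)'\to0$, because $(V'/V)''$ is bounded. Interpolate $-V'/V$ to the constant $\lambda$ on $[\phi_*-1,\phi_*]$. For large $\phi_*$ this gives (A).

Apply the preceding argument to a late slice, using the modified potential. For the perturbed solutions,

$$\dot p=-n\Gamma p+(1+p^2)|w|+O(e^{-\nu\tau}).\tag{23}$$

So $p\ge-Ce^{-\nu\tau}$, and $\phi$ decreases by at most $C/\nu$. This constant does not depend on the slice. If the slice is late enough, $\phi$ stays above $\phi_*$, and the solutions solve the original equations.

On each $\tau$-line, $\phi$ has a limit in $(\phi_*,\infty]$. A finite limit would give $\liminf p>0$ by (23), so $\phi\to\infty$.

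If the slope converges, (19) with its decaying error gives $|u|^2\to\epsilon_\infty/n$. The ratio of kinetic to potential energy is $|p|^2$, which therefore tends to $\epsilon_\infty/(n-\epsilon_\infty)$. ∎

## 7. Proof of Theorem 3

In this section we use the original Euclidean norm on $\phi$ and $p$. This affects only constants.

**Modifying the potential.** Let $\vartheta_0:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Set $\vartheta(\phi)=\vartheta_0(\iota\log(|\phi|/\iota))$, and define

$$\log\tilde V=\log V(0)+\vartheta\cdot\big(\log V-\log V(0)\big).$$

Then $\tilde V=V$ near $0$. For $j=1,2$ we have $|\nabla^j\vartheta|\le C\iota|\phi|^{-j}$. So $\tilde V$ has $\epsilon=O(\iota^2)$ and $\beta\le\|\nabla^2\log V(0)\|+O(\iota)$. Fix $\iota$ so that (A) holds.

Take $a$ small and $\delta\le a^2$. On the union of the charts about points of $\Omega$ we have $|\phi_0|\le2a+C\delta$. There the data are also data for $\tilde V$, and Theorem 1 applies with $Z=1$.

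In their development for $\tilde V$, the normal $\hat g$-geodesics from $\Omega$ exist for all $\tau\ge0$. They give continuous functions $(\phi,p)(\tau,x)$ on $[0,\infty)\times\Omega$. These satisfy (4) with error $O(\delta e^{-\nu\tau})$. In particular $|s|\le Ca$.

**Finding the observer.** We use Ważewski's retraction argument. Let $\mu$ be the positive definite matrix with $\mu^2+n\mu=-\nabla w(0)$. Put

$$\phi_+=(n+2\mu)^{-1}\big((n+\mu)\phi+p\big),\qquad\phi_-=(n+2\mu)^{-1}(\mu\phi-p),$$

so that $\phi=\phi_++\phi_-$. While $|\phi_\pm|\le2a$, equation (4) gives

$$\begin{gathered}\dot\phi_+=\mu\phi_++E_+,\qquad\dot\phi_-=-(n+\mu)\phi_-+E_-,\\ |E_\pm|\le Ca(|\phi_+|+|\phi_-|)+C\delta e^{-\nu\tau}\le Ca^2.\end{gathered}\tag{24}$$

Initially $|\phi_-|<2a$ on $\Omega$. On $\partial\Omega$,

$$\langle\phi_+,\phi_0\rangle\ge\tfrac12|\phi_0|^2-\tfrac1n|p||\phi_0|>\tfrac a3|\phi_0| .$$

So $|\phi_+|>a/3$ there, and $\phi_+|_{\partial\Omega}$ is homotopic to $\phi_0|_{\partial\Omega}$ in $\mathbb R^d\setminus\{0\}$.

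Let $T(x)=\inf\{\tau\ge0:|\phi_+(\tau,x)|\ge a/3\}$. For small $a$, (24) keeps $|\phi_-|<2a$ up to time $T(x)$. It also gives $\partial_\tau|\phi_+|>0$ whenever $|\phi_+|=a/3$ and $|\phi_-|\le2a$.

If $T$ were finite everywhere, this transversality would make it continuous. Since $T=0$ on $\partial\Omega$, the map $x\mapsto\phi_+(T(x),x)$ would extend $\phi_+|_{\partial\Omega}$ over the disc without zeros. This is impossible, so $T(x)=\infty$ for some $x$.

Let $\sigma$ be the $\tau$-line of this $x$, and let $L=\limsup(|\phi_+|+|\phi_-|)$ along it. Integrate the first equation of (24) from infinity and the second from zero. This gives $L\le CaL$, so $L=0$. Thus $(\phi,p)\to0$ along $\sigma$, and $\sigma$ has infinite proper length.

**Removing the modification.** Let $(\tau',y)$ lie in the past of $\sigma$. Project a causal curve from $(\tau',y)$ to $\sigma$ onto the slice $\tau'$. Since $h_{\tau'}\le Ce^{-4\nu(\tau-\tau')}h_\tau$, the projection has $h_{\tau'}$-length at most $C$. Therefore

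$$|(\phi,p)(\tau',y)-(\phi,p)(\tau',x)|\le C\delta e^{-\nu\tau'}.$$

So $|\phi|\le3a$ on $I^-(\sigma)\cap\{\tau\ge0\}$, and $\tilde V=V$ near the values taken there. This past set is a globally hyperbolic solution of the original equations, and it embeds in the original development.

The last estimate gives $(\phi,p)\to0$ uniformly on it. Then (7) and the decay of $s$ give $K\to I$. ∎

**Examples.** Take $\bar g$ Euclidean and $\phi_1=0$, and put $\varrho=\frac12|d\phi_0|^2+V(\phi_0)$.

- *Domain walls ($d=1$).* Let $\phi_0=x^1/L$, $H_0=e^{\omega(0)}$, and
$$\bar k=\mathrm{diag}\Big(\frac{\varrho}{(n-1)H_0}-\frac{n-2}2H_0,\ H_0,\dots,H_0\Big).$$
- *Monopoles ($d=n$, $V$ radial).* Let $\phi_0=x/L$. Give $\bar k$ the tangential eigenvalue $f(r)>0$ and the radial eigenvalue $(rf)'$, where $\frac12b^2f(r)^2$ is the mean of $\varrho$ over $B_r$.

Both constraints hold exactly. On $\{|\phi_0|<3a\}$ we have $\mathring K=O(a^2+L^{-2})$ and $D^j\mathcal I=O(L^{-1})$. For small $a$ and large $L$, Theorem 3 applies to the disc of radius $3aL/2$ in the first $d$ coordinates. It also applies to all sufficiently close data, without symmetry.

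## References

[AMV] A. Alho, F. C. Mena, J. A. Valiente Kroon, *The Einstein–Friedrich–nonlinear scalar field system and the stability of scalar field cosmologies*, Adv. Theor. Math. Phys. 21 (2017).

[B] L. Bernhardt, *Future stability of solutions of the Einstein-nonlinear scalar field system with decelerated expansion*, arXiv:2508.15303.

[BK] V. Branding, K. Kröncke, *Global existence of Dirac-wave maps with curvature term on expanding spacetimes*, Calc. Var. PDE 57 (2018).

[CB] Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford, 2009.

[Fo] G. Fournodavlos, *Future dynamics of FLRW for the massless-scalar field system with positive cosmological constant*, arXiv:2104.03771.

[FRS] G. Fournodavlos, I. Rodnianski, J. Speck, *Stable big bang formation for Einstein's equations: the complete sub-critical regime*, J. Amer. Math. Soc. 36 (2023).

[F1] H. Friedrich, *On the existence of n-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure*, Comm. Math. Phys. 107 (1986).

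[F2] H. Friedrich, *Hyperbolic reductions for Einstein's equations*, Class. Quantum Grav. 13 (1996).

[HR] J. M. Heinzle, A. D. Rendall, *Power-law inflation in spacetimes without symmetry*, Comm. Math. Phys. 269 (2007).

[KM] Y. Kitada, K. Maeda, *Cosmic no-hair theorem in power-law inflation*, Phys. Rev. D 45 (1992).

[L] A. Linde, *Monopoles as big as a universe*, Phys. Lett. B 327 (1994).

[M] P. Mondal, *A large data result for vacuum Einstein's equations*, arXiv:2502.11289.

[OPR] H. Oude Groeniger, O. Petersen, H. Ringström, *Formation of quiescent big bang singularities*, preprint, 2023.

[Re] A. D. Rendall, *Intermediate inflation and the slow-roll approximation*, Class. Quantum Grav. 22 (2005); arXiv:gr-qc/0501072.

[R1] H. Ringström, *Future stability of the Einstein-non-linear scalar field system*, Invent. Math. 173 (2008).

[R2] H. Ringström, *Power law inflation*, Comm. Math. Phys. 290 (2009).

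[R3] H. Ringström, *The Cauchy Problem in General Relativity*, EMS, 2009.

[SSTM] N. Sakai, H. Shinkai, T. Tachizawa, K. Maeda, *Dynamics of topological defects and inflation*, Phys. Rev. D 53 (1996); arXiv:gr-qc/9506068.

[SB] D. S. Salopek, J. R. Bond, *Nonlinear evolution of long-wavelength metric fluctuations in inflationary models*, Phys. Rev. D 42 (1990).

[V] A. Vilenkin, *Topological inflation*, Phys. Rev. Lett. 72 (1994).

[W] R. M. Wald, *Asymptotic behavior of homogeneous cosmological models in the presence of a positive cosmological constant*, Phys. Rev. D 28 (1983).
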